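\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\al}{\widetilde{\alpha}}
\newcommand{\hc}{\widehat{c}}
\newcommand{\del}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\MF}{\operatorname{\mathsf{MF}}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\RHom}{\operatorname{\mathsf{RHom}}}
\newcommand{\End}{\operatorname{\mathsf{End}}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HN}{\mathsf{HN}}
\newcommand{\tr}{\operatorname{\mathsf{tr}}}
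\newcommand{\str}{\operatorname{\mathsf{str}}}
\newcommand{\ch}{\operatorname{\mathsf{ch}}}
\newcommand{\Gr}{\operatorname{\mathsf{Gr}}}
\newcommand{\Spec}{\operatorname{\mathsf{Spec}}}

\begin{document}

\title[The exact Rouquier dimension of matrix factorizations]{The exact Rouquier dimension of categories of matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Rouquier dimension of the singularity category of every isolated complex hypersurface singularity. For a power series in $n$ variables with minimal exponent $\al$, it equals $\lfloor n-2\al\rfloor$.

The formula includes the critical case in which $n-2\al$ is an integer. We settle this case by lifting the derived category of a resolution to the derived category of the endomorphism ring of an arbitrary generator. It follows that the Rouquier dimension characterizes higher rational singularities.
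\end{abstract}

\maketitle

\section{Introduction}

Rouquier's dimension \cite{Rouquier} measures how many cones are needed to build a triangulated category $\mathcal T$ from one object. Let $\langle G\rangle_k$ consist of the direct summands of iterated extensions of $k$ finite sums of shifts of $G$. Then $\dim\mathcal T$ is the least $k$ such that $\mathcal T=\langle G\rangle_{k+1}$ for some $G$. This invariant was used to show that representation dimensions of algebras are unbounded, and Orlov conjectured that it recovers the dimension of a smooth variety from its derived category \cite{Orlov}. Its relation to Serre functors is studied in \cite{EL}.

Let $P=\C\llbracket x_1,\ldots,x_n\rrbracket$, let $f\in(x_1,\ldots,x_n)^2$ have an isolated critical point, and put $R=P/(f)$. The singularity category $D^{sg}(R)$ is the homotopy category $[\MF(P,f)]$ of matrix factorizations \cite{Buchweitz,Eisenbud}. It has dimension zero precisely if it has finitely many indecomposable objects, and this case is classical \cite{Knoerrer,BGS}.

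\begin{thm}[Kn\"orrer; Buchweitz, Greuel \& Schreyer]\label{T:ADE}
We have $\dim D^{sg}(R)=0$ if and only if $R$ is an ADE singularity.
\end{thm}

\noindent
In general, there is the following estimate \cite[Proposition 4.11]{BFK}.

\begin{thm}[Ballard, Favero \& Katzarkov]
If the Tyurina algebra of $R$ has Loewy length $\ell$, then $\dim D^{sg}(R)\leq 2\ell-1$.
\end{thm}

\noindent
Upper bounds for other rings are given in \cite{DT,Liu,DM}, see also \cite{Hara} for rational singularities and \cite{ET} for lower bounds. Loewy lengths are unbounded already for plane curves. This leaves the counterpart of Orlov's conjecture for singularities.

\begin{question}\label{Q}
Which invariant of $f$ is the dimension of $D^{sg}(R)$?
\end{question}

The \emph{minimal exponent} $\al_f$ is the smallest spectral number of $f$. Equivalently, $-\al_f$ is the largest root of the reduced Bernstein--Sato polynomial. We set
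\[
\hc_f=n-2\al_f\geq 0 .
\]
If $f$ is weighted homogeneous of degree $1$ with weights $w_i$, then $\hc_f=\sum(1-2w_i)$ is the central charge. Our main result answers Question \ref{Q}.

\begin{thm}\label{T:MAIN}
For every isolated hypersurface singularity $R=P/(f)$, we have
\begin{align}
\dim D^{sg}(R)=\lfloor \hc_f\rfloor .
\end{align}
\end{thm}

\begin{rem}
The critical case is $\hc_f\in\Z$, where the right hand side jumps. A standard way to prove a lower bound $k$ is to exhibit a $k$-parameter family of objects with a non-zero $k$-fold product of extension classes, cf.~\cite{Oppermann}. For the cone over a cubic sevenfold, where $\hc_f=3$, this approach leads to algebraic cycles of the kind predicted by the generalized Hodge conjecture. Our proof does not need families. Proposition \ref{P:lower} shows that, for \emph{every} generator, the trace of any degree $k$ endomorphism on a resolution is also the trace of a product of $k$ ghost maps.
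\end{rem}

A hypersurface is \emph{$j$-rational} if and only if $\al_f>j+1$, see \cite{FL,MPk}. For $j=0$, this is the usual notion of rational singularity. Since the inequality is strict, the next statement depends on the critical case of Theorem \ref{T:MAIN}.

\begin{cor}\label{C:MAIN}
Let $R$ be an isolated hypersurface singularity of Krull dimension $d\geq1$ and let $j\geq 0$. The following statements are equivalent.
\begin{itemize}
\item[(a)] $R$ is $j$-rational.
\item[(b)] $\dim D^{sg}(R)\leq d-2j-2$.
\end{itemize}
Moreover, $\dim D^{sg}(R)$ is constant in $\mu$-constant families, and no singularity in a small deformation of $R$ has a singularity category of larger dimension.
\end{cor}

\noindent
Here are some values given by Theorem \ref{T:MAIN}.
\begin{itemize}
\item[(a)] The ADE singularities are those with $\hc_f<1$, in agreement with Theorem \ref{T:ADE}.
\item[(b)] All other reduced plane curve singularities give dimension $1$. So do the simple elliptic and cusp hypersurface singularities, for which $\hc_f=1$.
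\item[(c)] The polynomial $x_1^{e_1}+\cdots+x_n^{e_n}$ gives dimension $\lfloor\sum(1-2/e_i)\rfloor$.
\item[(d)] The cone over any smooth hypersurface of degree $e\geq2$ in $\mathbb P^{n-1}$ gives dimension $\lfloor n(e-2)/e\rfloor$.
\end{itemize}

\section{Ghost maps between matrix factorizations}

This section contains the algebraic part of the argument. A factorization $X$ of $w$ is a $\Z/2$-graded free module with a chosen basis and an odd map $D_X$ such that $D_X^2=w$. Ranks are finite unless stated otherwise, and morphisms may have either parity. A morphism $\phi$ is a \emph{$G$-ghost} if $\Hom^*(G,\phi)=0$. Signs that play no role are written $\pm$.

We start with some known facts, cf.~\cite{Christensen,Rouquier,AIOT}.

\begin{lem}\label{L:basic}
The following statements hold.
\begin{itemize}
\item[(a)] $D^{sg}(R)=\langle G\rangle_k$ if and only if all composites of $k$ $G$-ghosts vanish.
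\item[(b)] Replacing $f$ by $f+x_{n+1}^2$ changes neither $\dim D^{sg}(R)$ nor $\hc_f$.
\item[(c)] If $f$ is a polynomial, then every object of $[\MF(P,f)]$ is a direct summand of a factorization with polynomial entries.
\end{itemize}
\end{lem}

\begin{proof}
(a) One direction is the ghost lemma. Conversely, starting from $X_0$, form triangles $\Hom^*(G,X_i)\otimes G\to X_i\to X_{i+1}$. This is possible as the category is Hom-finite and $2$-periodic. The maps $X_i\to X_{i+1}$ are ghosts. So $X_0\to X_k$ vanishes, and $X_0$ is a summand of its fibre, which lies in $\langle G\rangle_k$.

(b) Kn\"orrer \cite{Knoerrer} gives exact functors in both directions whose composites send $X$ to $X\oplus X[1]$. Hence the dimensions agree. The minimal exponent increases by $1/2$.

(c) The category is the thick closure of the Koszul factorization of the residue field \cite{Dyckerhoff}. This factorization is defined over $\C[x]$, and completion is fully faithful on the triangulated category it generates there.
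\end{proof}

Fix $l\geq1$ and $e\geq4$. Put
\[
g=y_1^e+\cdots+y_l^e,\qquad Q=P\llbracket y_1,\ldots,y_l\rrbracket .
\]
For $\mathbf j\in\{1,\ldots,e-1\}^l$, let $G_{\mathbf j}$ be the tensor product of the factorizations $(y_i^{j_i},y_i^{e-j_i})$, and let $G_g=\bigoplus_{\mathbf j}G_{\mathbf j}$.

\begin{lem}\label{L:Fermat}
Let $X\in[\MF(Q,g)]$ be a direct summand of a factorization with polynomial entries. Then every composite of $n+l$ $G_g$-ghosts with source $X$ vanishes.
\end{lem}

\begin{proof}
Let $B=\C[y,y']$, $\mathfrak n=(y,y')$ and $\overline B=B/(y^e-y'^e)$. Comparing dimensions in each degree with the normalization shows that $\mathfrak n^{e-1}\overline B\cong\bigoplus_{\zeta^e=1}B/(y-\zeta y')$. So $B/(y-y')$ is, up to shift, a summand of $B/\mathfrak n^{e-1}$ in $D^{sg}(\overline B)$. The sequence
\[
0\to B/\mathfrak n^{e-1}\to\bigoplus_{j=1}^{e-1}B/(y^j,y'^{\,e-j})\to\bigoplus_{j=1}^{e-2}B/(y^j,y'^{\,e-1-j})\to0,
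\]
whose second map takes consecutive differences, is exact, as one checks on monomials. Therefore the diagonal factorization of $y^e-y'^e$ is a summand of an extension of two sums of external products of factorizations $(y^j,y^{e-j})$ and $(y'^{j'},-y'^{\,e-j'})$, up to shifts.

We may assume that $X$ is defined over $\C[x,y_1,\ldots,y_l]$. For the rest of the proof we allow infinite ranks. Convolution with the diagonal factorization in the variables $x_1,\ldots,x_n,y_1,\ldots,y_{l-1}$ returns $X$ up to homotopy equivalence \cite{Dyckerhoff}. The diagonal in the variables $x$ is a Koszul complex with $n+1$ terms. Tensor it with the $l-1$ two-step extensions found above. This exhibits $X$ as a summand of a factorization with a filtration with $n+l$ layers. Each layer is a sum of shifts of objects
\[
\C[x]\otimes_\C\bigotimes_{i<l}(y_i^{j_i},y_i^{e-j_i})\otimes_\C X',
\]
where $X'$ is a free factorization of $y_l^e$ over $\C[y_l]$. Its cokernel determines $X'$ up to homotopy, and every $\C[y_l]/(y_l^e)$-module is a sum of cyclic modules. So each layer is a sum of shifts of objects $G_{\mathbf j}$. Now extend scalars to $Q$ and apply the ghost lemma, which permits infinite sums.
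\end{proof}

We also need to differentiate coefficients. Let $t_1,\ldots,t_r$ be part of a transcendence basis of $\C$ over $\Q$. Denote the commuting derivations $\del_{x_i},\del_{t_j}$ of $P$ and $Q$ by $\del_1,\ldots,\del_{n+r}$. Let $\mathsf T$ be the Koszul complex of $(\del_1f,\ldots,\del_{n+r}f)$ over $P$, with basis $\del_I=\del_{a_1}\wedge\cdots\wedge\del_{a_i}$. For a factorization $X$, define a linear map $c_X$ by
\begin{align}\label{E:c}
c_X(\del_I)=\frac1{i!}\sum_{s\in S_i}\operatorname{sgn}(s)\,(\del_{a_{s(1)}}D_X)\cdots(\del_{a_{s(i)}}D_X).
\end{align}
If $X$ factorizes $f$ or $g-f$, then $[D_X,\del_aD_X]=\pm\del_af$. So $c_X\colon\mathsf T\to\End(X)$ is a chain map, up to the sign of the differential.

The $\del_{x_i}f$ form a regular sequence. Hence the coefficient of $\del_{t_1}\wedge\cdots\wedge\del_{t_r}$ identifies $H_r(\mathsf T)$ with the annihilator of the $\del_{t_j}f$ in the Milnor algebra of $f$. We call a cycle $\sigma\in\mathsf T_r$ a \emph{socle cycle} if this coefficient spans the socle of the Milnor algebra.

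The next proof uses the boundary-bulk map and Serre duality, cf.~\cite{PV,Murfet}. It is modelled on the use of quantum dimensions in \cite{CR}.

\begin{prop}\label{P:criterion}
Let $f$ be a polynomial, let $l>r$ and let $\sigma$ be a socle cycle. If $c_M(\sigma)$ is not null-homotopic for some $M\in\MF(Q,g-f)$, then $\dim D^{sg}(R)\leq l-r-1$.
\end{prop}

\begin{proof}
Put $M_{\mathbf j}=M/(y_1^{j_1},\ldots,y_l^{j_l})M\in\MF(P,-f)$ and $G=\bigoplus M_{\mathbf j}^\vee$. Since $G_{\mathbf j}$ is the Koszul factorization of a regular sequence, there are natural quasi-isomorphisms, up to shift,
\[
\Hom_Q(G_{\mathbf j},E\otimes_PM)\simeq E\otimes_PM_{\mathbf j}=\Hom_P(M_{\mathbf j}^\vee,E)
\]
for $E\in\MF(P,f)$. So $-\otimes_PM$ sends $G$-ghosts to $G_g$-ghosts. Let $\mathcal J$ be the $(l-r)$-th power of the ideal of $G$-ghosts. By Lemma \ref{L:basic} (a), it suffices to derive a contradiction from $\mathcal J\neq0$.

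\emph{Step 1.} Let $C$ be a $\Z/2$-graded complex of finite free $P$-modules with cohomology of finite length. Local duality gives a natural isomorphism $H(C^\vee)\cong H(C)^*$ of degree $n$. The supertrace identifies $\Hom(E,E')^\vee$ with $\Hom(E',E)$. We obtain linear forms $\int$ on the algebras $\End^*(E)$ such that $(\phi,\chi)\mapsto\int\phi\chi$ is a perfect pairing between $\Hom^*(E',E)$ and $\Hom^*(E,E')$.

Hence $\mathcal J(E,E)\neq0$ for some indecomposable $E$. We may assume that $D_E\equiv0$ modulo $(x)$. Choose a homogeneous $0\neq\phi\in\mathcal J(E,E)$ that is annihilated on the right by the graded radical of $\End^*(E)$. After multiplying $\phi$ on the left, we also have $\int\phi\neq0$.

\emph{Step 2.} Let $\beta\in\mathsf T_i$ be a cycle with $i>0$. We claim that $c_E(\beta)$ lies in the radical. Put $H_{ab}=\del_a\del_bf(0)$. Differentiating $D_E^2=f$ twice gives
\[
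\del_aD_E\,\del_bD_E+\del_bD_E\,\del_aD_E\equiv H_{ab}\pmod{(x)} .
\]
Differentiating the cycle condition shows that $\beta(0)\in\bigwedge^i\ker H$. Modulo $(x)$, the operator $c_E(\beta)$ is thus a polynomial without constant term in anticommuting operators of square zero. So it is not invertible, which proves the claim.

It follows that $\beta\mapsto\int\phi\,c_E(\beta)$ is a non-zero multiple of the augmentation $H(\mathsf T)\to\C$. Consider the chain map
\[
\ch\colon\End(E)\cong\End(E)^\vee\xrightarrow{c_E^\vee}\mathsf T^\vee\cong\mathsf T,\qquad \chi\mapsto\sum_I\pm\str(\chi\,c_E(\del_I))\,\del_{I^c}.
\]
Local duality identifies $H_i(\mathsf T)^*$ with $H_{r-i}(\mathsf T)$. It sends the augmentation to a generator of the socle of $H_r(\mathsf T)$. By naturality, $\ch(\phi)$ is homologous to a non-zero multiple of $\sigma$.

\emph{Step 3.} Let $X=E\otimes_PM$, a factorization of $g$. As $\del_ag=0$, each $\del_aD_X$ is a closed endomorphism of $X$. It is a $G_g$-ghost: for a closed $\chi\colon G_g\to X$, the map $\del_a\chi$ is a null-homotopy of $\pm(\del_aD_X)\chi$, because $\del_aD_{G_g}=0$. So
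\[
\Theta=c_X(\del_1\wedge\cdots\wedge\del_{n+r})=\sum_I\pm c_E(\del_I)\otimes c_M(\del_{I^c})
\]
is a sum of composites of $n+r$ ghosts, and $\phi\otimes1$ is a sum of composites of $l-r$ ghosts. By Lemma \ref{L:basic} (c) and Lemma \ref{L:Fermat}, $(\phi\otimes1)\Theta$ is null-homotopic. The chain map $\str\otimes1\colon\End(X)\to\End(M)$ sends it to $\pm c_M(\ch(\phi))$. By Step 2, $c_M(\sigma)$ is null-homotopic, a contradiction.
\end{proof}

\section{Consequences of Goodwillie's theorem for resolutions}\label{S:3}

Let $L\subset\C$ be a finitely generated field with transcendence basis $t_1,\ldots,t_r$. Let $W\in(z)^2\subset L[z_1,\ldots,z_N]$ have an isolated critical point at the origin, where $N\geq4$. Put $A=L[z]_{(z)}$ and $S=A/(W)$. Let $\m$ be the maximal ideal of $S$ and $U$ its punctured spectrum. Choose a projective resolution $\pi\colon Y\to\Spec S$ which is an isomorphism over $U$, and put $D=\pi^{-1}(\m)$.

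\emph{All differential forms and all Hochschild and cyclic homology groups are taken over $\Q$.} Thus $\Omega^1_A$ is free of rank $\nu=N+r$. We write $\vol=dz_1\cdots dz_N\,dt_1\cdots dt_r$. For $V=Y$ or $U$, there is a natural decomposition \cite{Weibel}
\begin{align}\label{E:HKR}
\HH_{-k}(V)\cong\bigoplus_pH^{p+k}(V,\Omega_V^p).
\end{align}
A morphism $\psi\colon F\to F[k]$ of perfect complexes on $V$ has a \emph{trace} $\tr(\psi)\in\HH_{-k}(V)$, cf.~\cite{Keller}. Traces commute with pullback, are graded cyclic, and are additive on short exact sequences of complexes preserved by $\psi$.

\begin{lem}\label{L:trace}
Let $M\in D^b(S)$ and $k\geq1$. If $\psi\colon M\to M[k]$ vanishes in $D^{sg}(S)$, then $\tr(\psi|_U)=0$.
\end{lem}

\begin{proof}
The morphism $\psi$ factors through a perfect complex of $S$-modules. By cyclicity, its trace comes from $\HH_{-k}(S)=0$.
\end{proof}

Let $K^{\inf}$ be the fibre of the Chern character $K\otimes\Q\to\HN$ from $K$-theory to negative cyclic homology. It satisfies Zariski descent, and we use two further properties.

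\begin{thm}[\cite{Goodwillie,CHSW,LT}]\label{T:Kinf}
The following statements hold.
\begin{itemize}
\item[(a)] $K^{\inf}$ inverts every map of connective dg $\Q$-algebras that is surjective with nilpotent kernel on $H_0$.
\item[(b)] $K^{\inf}$ sends abstract blow-up squares of Noetherian $\Q$-schemes to cartesian squares.
\end{itemize}
\end{thm}

Part (a) of the next proposition is close to Pridham's treatment of the semiregularity map \cite{Pridham}. Part (b) adapts the cdh method used for cones in \cite{CHWW}.

\begin{prop}\label{P:real}
The following groups are contained in the $\Q$-span of traces of morphisms in $D^b(Y)$.
\begin{itemize}
\item[(a)] $\HH_{-k}(Y)$ for every $k\geq1$.
\item[(b)] $\m\cdot\HH_0(Y)$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\mathsf B\colon\HH_i\to\HN_{i+1}$ for Connes' operator and $\delta\colon\HN_{i+1}\to K^{\inf}_i$ for the boundary map.

(a) Let $\Q[\epsilon]=\Q\oplus\Q\epsilon$, where $\epsilon^2=0$ and $\epsilon$ has homological degree $k-1$. Let $Y[\epsilon]=(Y,\cO_Y\otimes\Q[\epsilon])$, with inclusion $i\colon Y\to Y[\epsilon]$. Given $\eta\in\HH_{-k}(Y)$, the class $u=\mathsf B(\epsilon\eta)\in\HN_0(Y[\epsilon])$ vanishes on $Y$. By Theorem \ref{T:Kinf} (a) and Zariski descent, $\delta u=0$. So $u$ is a rational combination of Chern characters of perfect complexes $\mathcal F$ on $Y[\epsilon]$.

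The derivation $\del_\epsilon$ defines a morphism $\Q[\epsilon]\to\Q[k]$ in the derived category of $\Q[\epsilon]$-bimodules. It induces morphisms $\mathcal F\to i_*i^*\mathcal F[k]$, with adjoints $\psi_{\mathcal F}\colon i^*\mathcal F\to i^*\mathcal F[k]$. It also induces a map
\[
\HH_0(Y[\epsilon])\to\HH_{-k}(Y[\epsilon],\cO_Y)\to\HH_{-k}(Y).
\]
Traces are natural in the bimodule of coefficients, so this map sends the Chern character of $\mathcal F$ to $\tr(\psi_{\mathcal F})$. By the K\"unneth formula, the image of $u$ in $\HH_0$ is $d\epsilon\cdot\eta\pm\epsilon\,\mathsf B\eta$, which is sent to $\pm\eta$. This proves (a).

(b) Let $S'$ be the localization of $S[\tau]$ at $1+\tau S[\tau]$. It is a local ring. Put $Y'=Y\otimes_SS'$ and $D'=D\otimes_SS'$. By the K\"unneth formula, taking the coefficient of $d\tau$ at $\tau=0$ defines a map
\[
\gamma\colon\HN_1(Y')\to\HH_1(Y')\to\HH_0(Y).
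\]
For $\eta\in\m\HH_0(Y)$, the class $u=\mathsf B(\tau\eta)$ vanishes on $D'$ and satisfies $\gamma(u)=\pm\eta$. By Theorem \ref{T:Kinf} (b), we have $\delta u=\pi^*v$ for some $v\in K^{\inf}_0(S')$ that vanishes on $S'/\m S'$. Both rings are local, so $v$ maps to zero in $K_0(S')\otimes\Q$. Hence $v=\delta u_0$ with $u_0\in\HN_1(S')$, and $u-\pi^*u_0$ comes from $K_1(Y')\otimes\Q$. The class $\gamma(\pi^*u_0)$ comes from $\HH_0(S)=S$, so it is the trace of an endomorphism of $\cO_Y$.

It remains to compute $\gamma$ on $K_1(Y')$. As $Y$ is regular, localization and homotopy invariance give an exact sequence
\[
K_1(Y)\to K_1(Y')\to K_0(\mathcal A),
\]
where $\mathcal A$ consists of the coherent sheaves on $Y[\tau]$ killed by an element of $1+\tau S[\tau]$. On $\mathcal N\in\mathcal A$, the operator $\tau$ is invertible and $\psi=\tau^{-1}$ is integral over $S$. So $\mathcal N$ is generated by a $\psi$-stable coherent $\cO_Y$-submodule $\mathcal E$, and there is an exact sequence
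\[
0\to\mathcal E[\tau]\xrightarrow{1-\tau\psi}\mathcal E[\tau]\to\mathcal N\to0 .
\]
Therefore $K_1(Y')$ is generated by $K_1(Y)$ and by classes of automorphisms $a=1-\tau\psi$. The map $\gamma$ vanishes on $K_1(Y)$. The image of $a$ in $\HH_1(Y')$ is represented by $a^{-1}\otimes a$, so $\gamma$ sends it to $\pm\tr(\psi)$.
\end{proof}

The following proposition is the key to the sharp lower bound. The passage to the endomorphism ring of a generator goes back to Auslander \cite{Auslander}.

\begin{prop}\label{P:lower}
Let $k\geq1$ and $G\in D^{sg}(S)$. If all composites of $k$ $G$-ghosts in $D^{sg}(S)$ vanish, then the restriction $\HH_{-k}(Y)\to\HH_{-k}(U)$ is zero.
\end{prop}

\begin{proof}
Replace $G$ by $G\oplus G[1]$, and represent it by a maximal Cohen--Macaulay module having $S$ as a direct summand. Let $\Gamma=\End_S(G)$, and let $\varepsilon\in\Gamma$ be the idempotent of that summand. By Proposition \ref{P:real} (a), it suffices to show that $\tr(\psi|_U)=0$ for every $\psi\colon F\to F[k]$ in $D^b(Y)$.

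Let $\mathcal G=\pi^*G$ be the \emph{underived} pullback. It is a coherent sheaf with an action of $\Gamma$. Since $Y$ is regular and proper over $S$, the complex $\RHom_Y(\mathcal G,F)$ of right $\Gamma$-modules has bounded and finitely generated cohomology. So it has a projective resolution $\Hom_S(G,T)$, where $T$ is a bounded above complex of summands of finite sums of copies of $G$. The action of $\psi$ is represented by a chain map $T\to T[k]$, again denoted $\psi$. Multiplying by $\varepsilon$ gives $T\simeq R\pi_*F$, compatibly with $\psi$. In particular, $T|_U\simeq F|_U$.

Let $Z_i$ be the cokernel of $T^{-i-1}\to T^{-i}$. Both $T$ and $\Hom_S(G,T)$ are exact in sufficiently negative degrees. Hence, for $i\gg0$, the sequence
\[
0\to Z_{i+1}\to T^{-i}\to Z_i\to0
\]
is exact and stays exact under $\Hom_S(G,-)$. Every morphism $G\to Z_i$ in $D^{sg}(S)$ comes from a module homomorphism \cite{Buchweitz}, and $G[1]\cong G$ by $2$-periodicity. So the connecting morphisms $Z_i\to Z_{i+1}[1]$ are $G$-ghosts for $i\gg0$.

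Fix such an $i$. The map $\psi$ raises degrees, so it preserves all subcomplexes $T^{\geq j}$ and induces zero on each $T^{\geq j}/T^{>j}$. By additivity, its trace on the bounded complex $T^{>-i}|_U$ is zero. On the quotient $T^{\leq-i}\simeq Z_i[i]$, it is given by a cocycle $T^{-i-k}\to Z_i$. That is, it is the shift of a composite
\[
Z_i\to Z_{i+1}[1]\to\cdots\to Z_{i+k}[k]\to Z_i[k].
\]
This contains $k$ ghosts and so vanishes in $D^{sg}(S)$. Its trace on $U$ is zero by Lemma \ref{L:trace}. Additivity now gives $\tr(\psi|_U)=0$.
\end{proof}

For the upper bound, we use part (b) of Proposition \ref{P:real}. Formula \eqref{E:c} makes sense for all polyvector fields on $A$, and $\iota$ denotes contraction.

\begin{prop}\label{P:upper}
Let $\sigma\in\bigwedge^i\operatorname{Der}_\Q(A)$ with $i\geq1$ and $\iota_{dW}\sigma=0$. If $c_M(\sigma)$ is null-homotopic for all $M\in\MF(A,W)$, then $\iota_\sigma(\eta|_U)=0$ in $H^p(U,\Omega_U^{p-i})$ for every $\eta\in\m H^p(Y,\Omega^p_Y)$.
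\end{prop}

\begin{proof}
The formula $(a_1,\ldots,a_i)\mapsto\frac1{i!}\sigma(da_1\wedge\cdots\wedge da_i)$ defines a Hochschild cocycle on $S$. It gives a natural transformation $\sigma_M\colon M\to M[i]$ on $D^b(S)$. On a complex of free modules with chosen bases, $\sigma_M$ is obtained, up to sign, by inserting the differential into all arguments of the cocycle. For the periodic complex of a factorization, this is $\pm c_M(\sigma)$. So $\sigma_M$ vanishes in $D^{sg}(S)$ for every $M$.

By naturality of traces in the bimodule of coefficients and Lemma \ref{L:trace},
\[
\sigma\cap\tr(\psi|_U)=\tr(\sigma_M\psi|_U)=0
\]
for every endomorphism $\psi$ of $M\in D^b(S)$. Taking $M=R\pi_*F$ and using Proposition \ref{P:real} (b), we get $\sigma\cap\eta|_U=0$.

The cap product with $\sigma$ is a morphism $\bigoplus\Omega^j_U[j]\to\bigoplus\Omega^j_U[j+i]$ in the derived category of $U$. Its component $\Omega^p_U[p]\to\Omega_U^{p-i}[p]$ can be computed locally, and is a non-zero rational multiple of $\iota_\sigma$. As $\eta$ lies in a single summand of \eqref{E:HKR}, the claim follows.
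\end{proof}

Finally, we need to know which classes on $U$ extend to $Y$. The complex $\mathsf C=(\Omega_A^\bullet\otimes_AS,\,dW\wedge)$ is exact on $U$. Its part in degrees $\geq j+1$ resolves $\Omega^j_U$, embedded by $dW\wedge$. Since $H^0(U,\cO_U)=S$ and $H^i(U,\cO_U)=0$ for $0<i<N-2$, we obtain isomorphisms
\begin{align}\label{E:rho}
\rho\colon H^{j+q+1}(\mathsf C)\xrightarrow{\ \sim\ }H^q(U,\Omega^j_U)\qquad(1\leq q\leq N-3).
\end{align}
They commute up to sign with $\iota_\sigma$ whenever $\iota_{dW}\sigma=0$.

Spread everything out over a smooth $\Q$-variety $\mathcal B$ with function field $L$. The inclusion $L\subset\C$ defines a point $b\in\mathcal B(\C)$. Let $\cO$ be the local ring of $\mathbb A^N\times\mathcal B_\C$ at $(0,b)$. It is faithfully flat over $A$, and $\Omega^\bullet_{\cO/\C}=\Omega^\bullet_A\otimes_A\cO$. So we may test over $\cO$ whether a class extends to $Y$. As $b$ is generic over $\Q$, its fibre is transversal to a Whitney stratification of $\{W=0\}$. By \cite[Corollary 3]{SaitoV}, the minimal exponent of $W\in\cO$ is therefore that of $W\in\C[z]$.

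The $D$-module $\mathcal H=\cO[1/W]/\cO$ has a Hodge filtration, and $F_q\mathcal H$ is the image of $I_qW^{-q-1}$, where $I_q$ is the Hodge ideal \cite{MP}. Let $\mathcal I\subset\mathcal H$ be the intersection cohomology module, with the induced filtration. Let $\widetilde V$ denote the microlocal $V$-filtration. We use the following results.
\begin{itemize}
\item[(H1)] $I_q+(W)=\widetilde V_W^{q+1}+(W)$, see \cite[Theorem 1]{SaitoV}.
\item[(H2)] For functions $w_1,w_2$ in separate variables, $\widetilde V_{w_1}^{\beta_1}\cdot\widetilde V_{w_2}^{\beta_2}\subset\widetilde V_{w_1+w_2}^{\beta_1+\beta_2}$. Moreover, $1\in\widetilde V_w^{\al_w}$, and $y^a\in\widetilde V_{y^e}^{(a+1)/e}$ for $0\leq a\leq e-2$. See \cite[(2.2.3)]{MSS} and \cite[(1.3.8), (2.2.4)]{SaitoV}.
\item[(H3)] $W^{-q-1}\in F_q\mathcal I$ if and only if $\al_W>q+1$, see \cite[Theorem 3.1]{CDM} and also \cite{Olano}.
\end{itemize}

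\begin{lem}\label{L:Hodge}
Let $1\leq q\leq N-3$.
\begin{itemize}
\item[(a)] Let $\omega\in\mathsf C^{j+q+1}$ be a cocycle with a lift $\omega'$ to $\Omega^{j+q+1}_{\cO/\C}$ such that $\omega'/W^{q+1}$ and $d(\omega'/W^{q+1})$ have coefficients in $I_qW^{-q-1}$. Then $z_i\,\rho(\omega)$ extends to $H^q(Y,\Omega^j_Y)$ for each $i$.
\item[(b)] If $\rho(\vol)\in H^q(U,\Omega_U^{\nu-1-q})$ extends to $H^q(Y,\Omega_Y^{\nu-1-q})$, then $\al_W>q+1$.
\end{itemize}
\end{lem}

\begin{proof}
We work over $\cO$. For $\mathcal M=\mathcal I$ or $\mathcal H$, consider the graded de Rham complex
\[
C(\mathcal M)=\bigl[\,\Omega^{j+1}\otimes\Gr^F_0\mathcal M\to\Omega^{j+2}\otimes\Gr^F_1\mathcal M\to\cdots\bigr],
\]
starting in degree $0$. The rule $\theta/W^{i+1}\mapsto(-1)^i\theta/i!$ defines a chain map from $C(\mathcal M)$ to the part of $\mathsf C\otimes\cO$ in degrees $\geq j+1$. It is an isomorphism on $U$. By Saito's direct image and decomposition theorems \cite{SaitoM}, $R\pi_*\Omega_Y^j$ is the direct sum of $C(\mathcal I)$ and a complex that vanishes on $U$. So the classes that extend to $Y$ are exactly those in the image of
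\[
H^q(C(\mathcal I))\to H^{j+q+1}(\mathsf C)\otimes\cO\xrightarrow{\rho}H^q(U,\Omega^j_U)\otimes\cO .
\]

(a) The form $\omega'/W^{q+1}$ defines a cocycle of $C(\mathcal H)$. The mixed Hodge module $\mathcal H/\mathcal I$ is supported on $\{z=0\}$, so $z_i$ annihilates $\Gr^F(\mathcal H/\mathcal I)$. Hence $z_i$ times our cocycle lies in the subcomplex $C(\mathcal I)$.

(b) The form $\vol$ is cohomologous in $\mathsf C\otimes\cO$ to $a\,\vol$ for some $a$ with $aW^{-q-1}\in F_q\mathcal I$. Since $W$ and all its first derivatives lie in $(z)$, the element $a$ is a unit. Now apply (H3).
\end{proof}

\section{Proof of Theorem \ref{T:MAIN} and Corollary \ref{C:MAIN}}

\begin{proof}[Proof of Theorem \ref{T:MAIN}]
By finite determinacy, we may assume that $f$ is a polynomial. By Lemma \ref{L:basic} (b), we may add squares of new variables to $f$.

\emph{The lower bound.} Let $k=\lfloor\hc_f\rfloor$. We may assume that $k\geq1$ and that $n=k+2q+2$ with $q\geq1$. Then $q\leq n-3$. Suppose that $D^{sg}(R)=\langle G\rangle_k$. By Lemma \ref{L:basic} (c), we may assume that $G$ has polynomial entries. Choose a finitely generated field $L$ over which $f$ and $G$ are defined, and apply Section \ref{S:3} with $W=f$ and $N=n$.

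The functor $D^{sg}(S)\to D^{sg}(R)$ acts on morphism spaces by $-\otimes_L\C$. So it is faithful and preserves $G$-ghosts, and all composites of $k$ $G$-ghosts in $D^{sg}(S)$ vanish. By Proposition \ref{P:lower} and \eqref{E:HKR}, the restriction
\begin{align}\label{E:zero}
H^{q+k}(Y,\Omega^q_Y)\to H^{q+k}(U,\Omega^q_U)
\end{align}
is zero. The scheme $Y$ has dimension $n-1=(q+k)+(q+1)$ and dualizing sheaf $\Omega_Y^{\nu-1}$. By Grothendieck duality and local duality, the cup product
\[
H^{q+k}(Y,\Omega^q_Y)\times H^{q+1}_D(Y,\Omega_Y^{\nu-1-q})\to H_D^{n-1}(Y,\Omega_Y^{\nu-1})
\]
has no kernel in the second variable. Let $\delta$ be the boundary map from the cohomology of $U$ to cohomology with supports in $D$. For every $\eta\in H^{q+k}(Y,\Omega_Y^q)$, the vanishing of \eqref{E:zero} gives
\[
\eta\cup\delta\rho(\vol)=\pm\delta\bigl(\eta|_U\cup\rho(\vol)\bigr)=0 .
\]
Hence $\delta\rho(\vol)=0$, so $\rho(\vol)$ extends to $Y$. Lemma \ref{L:Hodge} (b) yields $\al_f>q+1$. This means $\hc_f<k$, a contradiction. Thus $\dim D^{sg}(R)\geq k$.

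\emph{The upper bound.} Let $m=\lfloor\hc_f\rfloor+1$. We may assume that $n+m$ is even and at least $4$. Let $L_0$ be a finitely generated field of definition of $f$, with transcendence basis $t_2,\ldots,t_r$. Choose $t_1\in\C$ transcendental over $L_0$, put $L=L_0(t_1)$, and replace $f$ by $t_1f$. This changes neither $R$ nor $\al_f$. Put $l=m+r$. As $m>\hc_f$, there is an $e\geq4$ with
\begin{align}\label{E:e}
m-\hc_f\geq 2(l+2)/e .
\end{align}
We apply Section \ref{S:3} with $W=g-f$, $z=(x,y)$ and $N=n+l$. Set $q=(n+m)/2+r-1$. Then $r\leq q\leq N-3$ and $\nu=2q+2$. Define
\[
\xi=t_1\del_{t_1}+\frac1e\sum_{i=1}^ly_i\del_{y_i},\qquad a=\frac{(y_1\cdots y_l)^{e-2}}{y_1^2},\qquad\omega=\iota_\xi(a\,\vol).
\]
Since $\xi W=W$, we have $dW\wedge\omega=Wa\,\vol$. So $\omega$ is a cocycle in $\mathsf C^{2q+1}$, and $\rho(\omega)\in H^q(U,\Omega^q_U)$.

By (H2), $a\in\widetilde V_W^{\beta}$ for $\beta=\al_f+l-(l+2)/e$. By \eqref{E:e}, $\beta\geq q+1$. So (H1) provides an $a'\in I_q$ congruent to $a$ modulo $W$. Put $\omega'=\iota_\xi(a'\vol)$. Then $d(\omega'/W^{q+1})$ is the Lie derivative of $a'\vol/W^{q+1}$ along $\xi$. Its coefficient lies in $I_qW^{-q-1}$, because the flow of $\xi$ preserves the hypersurface and hence the Hodge filtration. By Lemma \ref{L:Hodge} (a), $y_1\rho(\omega)$ extends to $Y$. Therefore
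\begin{align}\label{E:ext}
\rho(y_1^2\omega)=\eta|_U\quad\text{for some }\eta\in\m H^q(Y,\Omega^q_Y).
\end{align}

Choose a socle cycle $\sigma$ with coefficients in $L[x]_{(x)}$, and let $h$ be its coefficient of $\del_{t_1}\wedge\cdots\wedge\del_{t_r}$. Then $\iota_{dW}\sigma=0$. We claim that $\iota_\sigma(y_1^2\omega)$ is not a coboundary in $\mathsf C$. Otherwise, it equals $dW\wedge\theta+W\theta'$ for forms $\theta,\theta'$ on $A$. Multiplying by $dW$ and cancelling $W$ gives
\[
y_1^2a\,\iota_\sigma\vol=\pm\,dW\wedge\theta' .
\]
Setting all $dt_j=0$ shows that $h\,(y_1\cdots y_l)^{e-2}$ lies in the Jacobian ideal of $W$. But this element spans the socle of the Milnor algebra of $W$, which is the tensor product of the Milnor algebras of $f$ and $g$. This proves the claim.

By \eqref{E:rho} and \eqref{E:ext}, we have $\iota_\sigma(\eta|_U)\neq0$. So Proposition \ref{P:upper} provides an $M\in\MF(A,W)$ for which $c_M(\sigma)$ is not null-homotopic. This remains true over the faithfully flat $A$-algebra $Q$. Proposition \ref{P:criterion} now gives $\dim D^{sg}(R)\leq l-r-1=\lfloor\hc_f\rfloor$.
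\end{proof}

\begin{proof}[Proof of Corollary \ref{C:MAIN}]
Since $d=n-1$, the inequality $\al_f>j+1$ is equivalent to $\hc_f<d-2j-1$, and hence to $\lfloor\hc_f\rfloor\leq d-2j-2$. Theorem \ref{T:MAIN} gives the equivalence of (a) and (b). The last statement follows because $\al_f$ is constant in $\mu$-constant families \cite{Varchenko} and lower semicontinuous under deformations \cite{Steenbrink}.
\end{proof}

\end{document}
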